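\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\labelenumi}{\textup{\roman{enumi})}}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\simil}{sim}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Art}{Art}
\newcommand{\RZ}{\mathrm{RZ}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\LT}{\mathrm{LT}}
\newcommand{\Div}{\mathrm{Div}^1}
\newcommand{\pds}{\pi_{\mathrm{ds}}}
\newcommand{\pnt}{\pi_{\mathrm{nt}}}
\newcommand{\psc}{\pi_{\mathrm{sc}}}
\newcommand{\cO}{\mathcal{O}}
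\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}

\title{Jacquet modules and the individual $\ell$-adic cohomology groups
of the Rapoport-Zink tower for GSp(4)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\rho$ be any irreducible smooth representation of the inner form of GSp(4) over a
$p$-adic field. We compute each Ext group from each cohomology group of the basic
Rapoport-Zink tower to $\rho$, as a representation of GSp(4) and of the Weil group.
The answer is complete, apart from the labelling of two summands when the $L$-parameter
of $\rho$ is supercuspidal and endoscopic.
\end{abstract}

\section{Introduction}
Let $F$ be a finite extension of $\Q_p$, $W$ its Weil group, and $D$ the quaternion
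division algebra over $F$. Put $G=\GSp_4(F)$ and $J=\mathrm{GU}_2(D)$.
The group $G\times J\times W$ acts on the compactly supported $\ell$-adic cohomology
$H^i_{\RZ}$ of the basic Rapoport-Zink tower for $\GSp_4$.
For an irreducible smooth representation $\rho$ of $J$, put
\[
 H^{i,j}[\rho]=\Ext^j_J(H^i_{\RZ},\rho)^{\sm},\qquad
 H[\rho]=\sum_{i,j}(-1)^{i+j}H^{i,j}[\rho].
\]

For $F=\Q_p$, Mieda \cite{M1} proved that $\sum_{\rho\in\Pi^J_\phi}H[\rho]$ and
$-4\sum_{\pi\in\Pi^G_\phi}\pi$ have the same character on regular elliptic elements,
under assumptions on the $L$-packets $\Pi^G_\phi$ and $\Pi^J_\phi$.
Hansen, Kaletha and Weinstein \cite{HKW} extended this to a single $\rho$ and to general
groups. These formulas do not see the degrees, the action of $W$, or induced
representations. Finer results are known for the supercuspidal part of the cohomology.
Its degrees are studied in \cite{IM}, \cite{M2} and \cite{Ha2}.
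Hamann \cite{Ha1} computed $H^{i,j}[\rho]$ for supercuspidal $L$-parameters when $p>2$
and $F/\Q_p$ is unramified. For $F=\Q_p$, Ito and Mieda have announced a description of
the supercuspidal part that includes the Saito-Kurokawa packets \cite{M3}.

Here we compute all of $H^{i,j}[\rho]$, for every $\rho$, $i$, $j$ and $F$.
The statement needs some notation, which is made precise in Section \ref{sec:rep}.
Put $\nu=|\cdot|_F$, and put $\ang{\sigma}=\sigma^\vee\otimes\nu^{3/2}$ for a
representation $\sigma$ of $W$. Let $\K$ be the non-split $\ell$-adic representation of
$W$ with subrepresentation $\nu$ and quotient $1$.

Let $\tau$ be an irreducible representation of $D^\times$, with $L$-parameter
$\phi_\tau$ and central character $\omega_\tau$. Define representations $\pi_i$ of
$\GL_2(F)$ and $\sigma_i$ of $W$ by
\begin{align*}
 (\pi_3,\sigma_3)&=(\mathrm{JL}(\tau),\phi_\tau)&&\text{if }\dim\tau>1,\\
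 (\pi_3,\sigma_3)&=(\St_2\otimes\eta,\eta\nu^{1/2}),\quad
 (\pi_4,\sigma_4)=(\eta\circ\det,\eta\nu^{-1/2})&&\text{if }\tau=\eta\circ\Nrd,
\end{align*}
and $\pi_i=0$ in all other cases. For a character $\chi$ of $F^\times$, put
$\chi'=\omega_\tau\chi^{-1}$. Induction from the Siegel parabolic subgroups gives
representations $I_J(\tau,\chi)$ and $I_G(\pi_i,\chi)$.
The former is reducible exactly when $(\tau,\chi)$ is \emph{special}, that is,
of one of the following types:
\begin{itemize}
 \item[(a)] $\chi=\xi\nu^{\pm1/2}$, where $\xi^2=\omega_\tau$ and $\tau\neq\xi\circ\Nrd$;
 \item[(b)] $\chi=\eta\nu^{\pm3/2}$, where $\tau=\eta\circ\Nrd$.
\end{itemize}
We then write $S_J(\tau,\chi)$ and $S_G(\pi_i,\chi)$ for the socles.
In type (a), let $\psc$ be the supercuspidal representation of $G$ with parameter
$\phi_\tau\oplus(\xi\otimes S_2)$. For a special pair, put
\[
 \Theta^i(\tau,\chi)=\begin{cases}
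 \psc&\text{in type (a), if $(\chi,i)=(\xi\nu^{1/2},3)$ or $(\xi\nu^{-1/2},4)$},\\
 \St_G\otimes\eta&\text{in type (b), if $(\chi,i)=(\eta\nu^{3/2},3)$},\\
 \eta\circ\simil&\text{in type (b), if $(\chi,i)=(\eta\nu^{-3/2},6)$},\\
 0&\text{otherwise.}\end{cases}
\]

\begin{thm}\label{thm:main}
Every irreducible smooth representation $\rho$ of $J$ falls under one of the cases
below. The representations $H^{i,j}[\rho]$ of $G\times W$ are as follows, and those not
listed are zero.
\begin{enumerate}
\item Suppose that $\rho=I_J(\tau,\chi)$ is irreducible. For $\pi_i\ne0$, choose
 $\chi_i\in\{\chi,\chi'\}$ different from $\sigma_i$. Then
 $H^{i,0}[\rho]\cong I_G(\pi_i,\chi_i)\boxtimes\ang{\sigma_i}$.
\item Suppose that $\rho=S_J(\tau,\chi)$ with $(\tau,\chi)$ special. Then
 $H^{i,1}[\rho]\cong\Theta^i(\tau,\chi')\boxtimes\ang{\chi'}$, and there is an exact
 sequence
 \[
 0\to S_G(\pi_i,\chi)\boxtimes\ang{\sigma_i}\to H^{i,0}[\rho]\to
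 \Theta^i(\tau,\chi)\boxtimes\ang{\chi}\to0.
 \]
 It splits, with one exception:
 $H^{3,0}[\St_J\otimes\eta]\cong(\St_G\otimes\eta)\boxtimes(\K\otimes\eta^{-1})$.
\item Suppose that $\rho$ is supercuspidal and that its parameter $\phi$ is non-trivial
 on $\mathrm{SL}_2$. Then $\phi=\phi_0\oplus(\sigma\otimes S_2)$, where $\sigma$ is an
 irreducible representation of $W$, and $\phi_0$ is an irreducible representation of $W$
 or zero. Let $\pds$ be the non-supercuspidal member of $\Pi^G_\phi$ and $\pnt$ its
 Aubert dual. If $\phi_0\ne0$, let $\psc$ be the other member. Then
 \[
 H^{3,0}[\rho]\cong\bigl(\pds\boxtimes\ang{\sigma\nu^{1/2}}\bigr)\oplus
 \bigl(\psc\boxtimes\ang{\phi_0}\bigr),\qquad
 H^{4,0}[\rho]\cong\pnt\boxtimes\ang{\sigma\nu^{-1/2}}.
 \]
\item Suppose that $\rho$ is supercuspidal and that $\phi$ is trivial on
 $\mathrm{SL}_2$. Then $H^{3,0}[\rho]\cong\bigoplus_\sigma\pi_\sigma\boxtimes\ang{\sigma}$
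 for a bijection $\sigma\mapsto\pi_\sigma$ from the set of irreducible summands of $\phi$
 onto $\Pi^G_\phi$.
\end{enumerate}
\end{thm}

For example, the non-zero groups for the Steinberg representation are
\begin{equation}\label{eq:St}
 H^{3,0}[\St_J]=\St_G\boxtimes\K,\quad
 H^{4,0}[\St_J]=S_G(1,\nu^{3/2})\boxtimes\nu^2,\quad
 H^{6,1}[\St_J]=1\boxtimes\nu^3 .
\end{equation}
So the factor $4$ in Mieda's formula arises here as $2+1+1$, from three different
representations of $G$. The theorem also shows that $H^i_{\RZ}\neq0$ exactly for
$i=3,4,6$ (Corollary \ref{cor:degrees}).

The new content lies in i)--iii), although for $F=\Q_p$ we claim no priority over Ito
and Mieda for the supercuspidal constituents. Part iv) is \cite[Theorem 1.3]{Ha1}
without the restriction on $F$. It rests on the comparison of $L$-parameters in
\cite{DHKZ}, which i)--iii) do not need. As in \cite{Ha1}, when $\phi$ in iv) is
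reducible we do not decide which of the two bijections occurs.

Our method is to compute the Jacquet modules of $H^i_{\RZ}$.
The quotient of the tower by the unipotent radical of a parabolic subgroup of $J$ has
two strata. This is a simple instance of the compatibility of Hecke operators with
Eisenstein series (cf.\ \cite{Ha3}), and it resembles Kudla's filtration \cite{Ku}.
The closed stratum is induced from the Lubin-Tate tower for $\GL_2$. The open stratum is
governed by the quadric $x_1\wedge y_1+x_2\wedge y_2=0$ in a Banach-Colmez space, whose
twisted Jacquet modules can be found by hand. The same quadric governs the Siegel
Jacquet module for $G$. For supercuspidal $\rho$ we also split a Hecke operator into
four invertible functors, an idea used for supercuspidal parameters in
\cite[\S X.2]{FS}, \cite{AL} and \cite{Ha1}. Our use of the Zelevinsky duality goes back
to Fargues, and follows \cite{M2} and \cite{Ha2}.

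Sections \ref{sec:rep} and \ref{sec:RZ} fix notation and state the results that we
quote. Section \ref{sec:quadric} treats the quadric, and Section \ref{sec:Jacquet} the
Jacquet modules. In Section \ref{sec:spectral} we find the length of the cohomology for
supercuspidal $\rho$. Theorem \ref{thm:main} is proved in Section \ref{sec:comp}.

\bigbreak\noindent{\bfseries Notation}

Fix a prime $\ell\ne p$ and an isomorphism of $\Lambda=\overline{\Q}_\ell$ with
$\mathbb{C}$. We identify characters of $F^\times$ and of $W$ through the map $\Art$
that sends a uniformizer $\varpi$ to a geometric Frobenius element, so $\nu=\Lambda(1)$.
Representations are twisted by characters of $F^\times$ through $\simil$, $\det$ or
$\Nrd$. We write $S_n$ for the irreducible $n$-dimensional representation of
$\mathrm{SL}_2$, and view $L$-parameters of $G$ and $J$ as four-dimensional
representations. For a parabolic subgroup $P$ with modulus character $\delta_P$, we
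write $\ind_P$ for unnormalized induction, and $i_P$, $r_P$ for the normalized induction
and Jacquet functors. The superscript $\sm$ means smooth vectors.

\section{Notation on representations of $G$ and $J$}\label{sec:rep}
Let $U=F^4$, with symplectic basis $e_1,e_2,f_1,f_2$, and put $X=Fe_1+Fe_2$.
Let $P=M_PN$ and $Q=M_QN_Q$ be the stabilizers in $G$ of $X$ and of $Fe_1$.
We identify $M_P$ with $\GL_2(F)\times F^\times$ by $g\mapsto(d,a)$, where $d$ is the
action on $U/X$ and $a=\simil(g)/\det d$. Then $\delta_P=|a|^3$, and we put
$I_G(\pi,\chi)=i_P(\pi\boxtimes\chi)$. In the same way, a proper parabolic subgroup
$P_J=M_JN_J$ of $J$ has $M_J=D^\times\times F^\times$ and $\delta_{P_J}=|a|^3$, and we
put $I_J(\tau,\chi)=i_{P_J}(\tau\boxtimes\chi)$.
We identify $M_Q$ with $F^\times\times\GL_2(F)$ through the actions $c$ on $Fe_1$ and
$m$ on $e_1^\perp/Fe_1$. Then $\delta_Q=|c|^4|\det m|^{-2}$.

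We use the local Langlands correspondences of \cite{GT1} and \cite{GT2}, and the
following facts. For (R1) and (R2), see these papers and \cite[Chapter 2]{RS}, where
$I_G(\pi,\chi)$ is written $\chi'^{-1}\pi\rtimes\chi'$.
\begin{itemize}
\item[(R1)] If $(\tau,\chi)$ is not special, then $I_J(\tau,\chi)\cong I_J(\tau,\chi')$
 is irreducible. If it is special, then $I_J(\tau,\chi)$ is a non-split extension of
 $S_J(\tau,\chi')$ by $S_J(\tau,\chi)$, and these two are irreducible and distinct.
 In the special case the same holds for $I_G(\pi_i,\chi)$ when $\pi_i\neq0$.
\item[(R2)] In type (a), $S_J(\tau,\xi\nu^{1/2})$ has the discrete parameter
 $\phi=\phi_\tau\oplus(\xi\otimes S_2)$, and
 $\Pi^G_\phi=\{S_G(\pi_3,\xi\nu^{1/2}),\psc\}$.
 The parameter of a supercuspidal representation of $J$ is discrete, and is as in iii)
 or iv) of Theorem \ref{thm:main}. In iv), $\Pi^G_\phi$ consists of supercuspidal
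 representations, as many as $\phi$ has irreducible summands. In iii), put
 \[
  I^\pm=I_G(\pi_0,\sigma\nu^{\pm1/2})\ \text{ if }\phi_0\ne0,\qquad
  I^\pm=i_Q(\epsilon\nu^{\pm1}\boxtimes\pi_0\nu^{\mp1/2})\ \text{ if }\phi_0=0 .
 \]
 Here $\pi_0$ denotes the supercuspidal representation of $\GL_2(F)$ with parameter
 $\phi_0$, respectively $\sigma$, and $\epsilon\ne1$ is a quadratic character with
 $\sigma\epsilon\cong\sigma$, determined by $\phi$. Both $I^\pm$ are non-split, with
 constituents $\pds$ and $\pnt$. We have $\pds\subset I^+$ and $\pnt\subset I^-$.
\item[(R3)] An irreducible representation $\pi$ of $G$ or $J$ satisfies
 $\pi^\vee\cong\pi\otimes\omega_\pi^{-1}$ (\cite{ET}, for $\mathrm{GSpin}_5$).
\item[(R4)] (\cite[Chapters II--IV]{SS}) The category of representations of $J$ with a
 given central character has global dimension $1$. In the corresponding category for
 $G$, the groups $\Ext^{\ge2}$ vanish between $\pds$, $\pnt$ and supercuspidal
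 representations. The Bernstein-Zelevinsky duality $\mathbb{D}$ sends an irreducible
 supercuspidal $\pi$ to $\pi^\vee[-1]$, $\pds$ to $\pnt^\vee[-2]$, and $\pnt$ to
 $\pds^\vee[-2]$. The Euler-Poincar\'e pairing equals the elliptic pairing of characters.
\end{itemize}

Let $\wt\chi$ be the space of functions $a\mapsto\chi(a)f(v_F(a))$ on $F^\times$, with
$f$ a polynomial. It is the injective hull of $\chi$ among smooth representations.
Its endomorphism $\partial=\varpi-\chi(\varpi)$ is surjective with kernel $\chi$.
By Frobenius reciprocity, $\wt I(\chi)=I_J(\tau,\wt\chi)$ is injective among
representations with central character $\omega_\tau$.

\begin{lem}\label{lem:inj}
If $(\tau,\chi)$ is special, there are surjections
$\lambda\colon\wt I(\chi)\to\wt I(\chi')$ and $\mu\colon\wt I(\chi')\to\wt I(\chi)$,
with kernels $S_J(\tau,\chi)$ and $S_J(\tau,\chi')$, such that $\mu\lambda=\partial$.
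\end{lem}

\begin{proof}
The representation $\wt I(\chi)$ is a union of representations of finite length, and by
Frobenius reciprocity its socle is $S_J(\tau,\chi)$. So it is the injective hull of
$S_J(\tau,\chi)$, and is indecomposable. By (R4), $\wt I(\chi)/S_J(\tau,\chi)$ is
injective. It contains $S_J(\tau,\chi')$, hence has the form $\wt I(\chi')\oplus V$.
Its quotient by $S_J(\tau,\chi')$ is $\wt I(\chi)/I_J(\tau,\chi)$, which $\partial$
identifies with the indecomposable representation $\wt I(\chi)$. Thus $V=0$, and the two
quotient maps give $\lambda$ and $\mu$.
\end{proof}

\section{Rapoport-Zink tower for GSp(4)}\label{sec:RZ}
\subsection{The tower at infinite level}
We work with v-sheaves over $\overline{\mathbb{F}}_p$ and with vector bundles on the
Fargues-Fontaine curve of $F$ \cite[Chapter II]{FS}. Put $\cE_1=\cO(1/2)$, with its
pairing $\wedge\colon\cE_1\times\cE_1\to\cO(1)$, and let $B$ be its space of global
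sections. Let $\cE$ be the orthogonal sum $\cE_1\oplus\cE_1$. Its similitude group is
$J$. Its Lagrangian subbundles of degree $1$ correspond to the isotropic lines in $D^2$.
We call them \emph{rational}; they form the profinite set $J/P_J$.
Let $\cE_0$ be the one fixed by $P_J$. We identify $\cE/\cE_0$ with $\cE_1$, on which
$(d,a)\in M_J$ acts by $d$.

Let $\cT$ be the space of non-zero sections $t$ of $\cO(1)$. Sending $t$ to its divisor
$\infty$ makes $\cT$ an $F^\times$-torsor over $\Div$. By Lubin-Tate theory, $w\in W$
acts on its geometric fiber by $\Art^{-1}(w)$. The tower at infinite level is
\[
 \cM=\{(\alpha,t)\mid \alpha\colon U\otimes\cO\to\cE,\ t\in\cT,\
 \ang{\alpha u,\alpha v}=t\ang{u,v}\}\longrightarrow\Div ,
\]
on which $(g,h)\in G\times J$ acts by $\alpha\mapsto h\alpha g^{-1}$ and
$t\mapsto\simil(h)\simil(g)^{-1}t$ (see \cite[Lectures 23, 24]{SW} and
\cite[\S IX.3]{FS}). The map $\alpha$ is an isomorphism away from $\infty$, and its
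fiber $\alpha(\infty)$ has Lagrangian kernel and image.
Similarly, let $\LT$ be the space of injective maps $\cO^2\to\cE_1$. It maps to $\cT$ by
the determinant.

For a space over $\Div$, we write $H^i_c$ for the cohomology of the geometric fiber,
with its action of $W$. Thus $H^i_{\RZ}=H^i_c(\cM)$. Other spaces are first pulled back
to $\Div$, so $W$ acts trivially on their cohomology. Groups act by push-forward.
We use the six functors with coefficients in $\Lambda$ obtained from \cite{Sc} by
\'etale realization, as in \cite{HHS}. They satisfy excision, and on the stack of
$\GSp_4$-bundles they give the theory of \cite{FS}.
The following standard facts will be used freely.
\begin{itemize}
\item[(C1)] The sections of $\cO(1/n)$ form a perfectoid open disc. Its cohomology is a
 line in degree $2$. Translations act trivially on this line, and an automorphism $d$ of
 $\cO(1/n)$ acts by $|\Nrd d|$. Hence $H^1_c(B\setminus0)=1$ and
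 $H^2_c(B\setminus0)=|\Nrd|$ as representations of $D^\times$.
 A bundle of affine lines over the divisor $\infty$ contributes $\nu^{-1}[-2]$.
\item[(C2)] If $R$ is a parabolic subgroup of $G$ or $J$ with unipotent radical $N_R$,
 then $r_R(H^i_{\RZ})=H^i_c(\cM/N_R)\otimes\delta_R^{1/2}$. Indeed $N_R$ acts freely,
 and $R$ acts on $C_c^\infty(N_R)_{N_R}$ by $\delta_R$.
\item[(C3)] We have $H^i_c(J\times^{P_J}S)=\ind_{P_J}H^i_c(S)$, and likewise for other
 parabolic subgroups. If $N_J$ acts trivially on $H^i_c(S)$, this has no supercuspidal
 subquotient.
\end{itemize}

The $J$-module $(H^i_{\RZ})^K$ is finitely generated for each compact open
$K\subset G$, and $H^{i,j}[\rho]$ has finite length \cite[\S I.7, \S IX.3]{FS}.
Fix a point $t_0$ in the geometric fiber of $\cT$. Multiplication by $\eta(t/t_0)$ gives
\begin{equation}\label{eq:twist}
 H^{i,j}[\rho\otimes\eta]\cong H^{i,j}[\rho]\otimes(\eta\boxtimes\eta^{-1}).
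\end{equation}
The valuation of $t/t_0$ grades $H^i_{\RZ}$, and $\varpi\in J$ shifts this grading by
$2$. So $H^i_{\RZ}$ is free over $\Lambda[\varpi^{\pm1}]$. Therefore $H^{i,j}[\rho]$ is
computed by an injective resolution of $\rho$ among representations with central
character $\omega_\rho$, as in \cite[\S3.1]{M1}. It vanishes for $j\ge2$, and for
$j\ge1$ if $\rho$ is supercuspidal.

\subsection{Two known results}
\begin{thm}[\cite{Ca}, \cite{Dat}]\label{thm:LT}
We have $\Hom_{D^\times}(H^{i-2}_c(\LT),\tau)^{\sm}\otimes\nu\cong
\pi_i\boxtimes\ang{\sigma_i}$, where $\nu$ twists the action of $W$.
An irreducible subquotient of $H^*_c(\LT)$ under $\GL_2(F)\times W$ whose first factor
is supercuspidal lies in degree $1$, and has the form
$\pi^\vee\boxtimes\phi_\pi\nu^{-1/2}$. Moreover
$R\Hom_{\GL_2(F)}(R\Gamma_c(\LT),\St_2)\cong\K[1]$, with trivial action of $D^\times$.
\end{thm}

\begin{thm}[\cite{M1}, {\cite[Theorem 1.0.2]{HKW}}, \cite{CG}]\label{thm:ell}
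For a discrete parameter $\phi$ and $\rho\in\Pi^J_\phi$, the character of
$H[\rho]+(4/\#\Pi^G_\phi)\sum_{\pi\in\Pi^G_\phi}\pi$ vanishes on regular elliptic
elements.
\end{thm}

The character identities assumed in \cite{HKW} are proved for our groups in \cite{CG}.
By the last assertion of (R4), every supercuspidal representation has coefficient zero
in this virtual representation. In case iii), $\pds$ and $\pnt$ have equal coefficients
in it.

\section{Cohomology of a quadric}\label{sec:quadric}
For $\beta\colon U\otimes\cO\to\cE_1$, put $x_i=\beta(e_i)$ and $y_i=\beta(f_i)$. Let
\[
 Z=\{\beta\in\Hom_F(U,B)\mid x_1\wedge y_1+x_2\wedge y_2=0\}.
\]
A generically surjective $\beta$ lies in $Z$ if and only if its kernel is Lagrangian.
The group $G\times D^\times$ acts on $Z$ by $\beta\mapsto d\beta g^{-1}$.
We identify $N$ with the symmetric matrices $n$, acting by $(x,y)\mapsto(x,y+nx)$.
Characters of $N$ then correspond to binary quadratic forms, and we call a character
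degenerate if its form is. Recall that the functors $V\mapsto V_{N,\psi}$ are exact, and
that they all vanish on a smooth $N$-module $V$ only if $V=0$.

\begin{prop}\label{prop:Z}
\begin{enumerate}
\item The space $H^*_c(Z)_N$ is finite-dimensional. Its composition factors under
 $D^\times$ are among $|\Nrd|^k$, $k=1,2,3$. The factor $|\Nrd|^3$ occurs once, in
 degree $6$, and $m_s=\mathrm{diag}(1,1,s,s)\in G$ acts on it by $|s|^{-3}$.
\item Let $\psi\ne1$. Then
 $H^{k+2}_c(Z)_{N,\psi}\cong C^\infty(O_\psi)\otimes|\Nrd|^k$ for $k=1,2$, and the other
 degrees vanish. The $D^\times$-space $O_\psi$ is a point if $\psi$ is degenerate.
 Otherwise it is empty, or is $D^\times/E^\times$ for a quadratic subfield $E\subset D$.
\end{enumerate}
In particular $H^i_c(Z)$ is finite-dimensional for $i\ge5$.
\end{prop}

\begin{proof}
A non-zero section $x$ of $\cE_1$ vanishes nowhere. So $x\wedge-$ gives an exact sequence
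$0\to\cO\to\cE_1\to\cO(1)\to0$. On sections, $x\wedge-$ is pro-\'etale locally
surjective with kernel $Fx$.

i) Cut $Z$ into the loci $\{x_1\ne0\}$, $\{x_1=0,\ x_2\neq0\}$ and $\{x=0\}$.
Forgetting $y_1$ makes the first a torsor over $(B\setminus0)\times B^2$ under the
subgroup $F\subset N$ with coordinate $n_{11}$. Forgetting $y_2$ makes the second a
torsor over $(B\setminus0)\times B$ under the subgroup with coordinate $n_{22}$.
The third is $B^2$. On these three bases $N$ acts by fiberwise translations, hence
trivially on cohomology. So the $N$-coinvariants of the cohomology of each locus are the
cohomology of its base, and we apply (C1). The factor $|\Nrd|^3$ is the top cohomology
of the first base. On it, $m_s$ acts by $|s|^{-2}$ through $y_2$, and by $|s|^{-1}$
through $C_c^\infty(F)_F$.

ii) For $x\ne0$, the map $\cE_1^2\to\cO(1)$, $y\mapsto\sum x_i\wedge y_i$, is
surjective. Its kernel has rank $3$, degree $1$ and slopes at most $1/2$.
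So it is $\cO(1/3)$ unless it contains a copy of $\cE_1$. Since
$x_i\wedge d_iv=\bar d_ix_i\wedge v$, the latter happens exactly when $x_1$ and $x_2$
are linearly dependent over $D$. Over the other $x\ne0$, the fiber of $Z$ is a disc on
which $N$ acts by translations. Over $x=0$ the action is trivial. By (C1), these loci do
not contribute to the $\psi$-coinvariants.

The locus of dependent $x\neq0$ is the disjoint union of $\{x_2=dx_1,\ d\in O_D\}$ and
$\{x_1=dx_2,\ d\in\mathfrak{m}_D\}$. Over the first part, the equation of $Z$ reads
$y_1+\bar dy_2=cx_1$ with $c\in F$. So this part of $Z$ is
\[
 \{(d,c,x_1,y_2)\}=O_D\times F\times(B\setminus0)\times B .
\]
The group $D^\times$ conjugates $d$, fixes $c$, and acts naturally on $x_1$ and $y_2$.
An element $n\in N$ translates $y_2$, and adds
$q_d(n)=n_{11}+(d+\bar d)n_{12}+d\bar d\,n_{22}$ to $c$.
By Fourier transform in $c$, the $\psi$-coinvariants of $C_c^\infty(O_D\times F)$ are
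the locally constant functions on the set of those $d$ for which $\psi$ factors through
$q_d$. The second part is symmetric. For a given $\psi$ at most one of the two parts
contributes, and the condition prescribes the reduced trace and norm of $d$.
By the Skolem-Noether theorem, the solutions form the set $O_\psi$ described above.
Finally, $(B\setminus0)\times B$ contributes $|\Nrd|^k$ in degree $k+2$ for $k=1,2$.

For $i\geq5$, ii) shows that $N$ acts trivially on $H^i_c(Z)$, and then i) gives the
last assertion.
\end{proof}

Let $Z^\circ\subset Z$ be the open locus where $\beta$ is surjective, and $Z^\flat$ its
complement. A proper subsheaf of $\cE_1$ has slopes $\le0$, so it is trivial if it is
generated by sections. It follows that $\beta\in Z^\flat$ if and only if $\beta$ kills a
Lagrangian subspace of $U$.

\begin{lem}\label{lem:flat}
There is a $G\times D^\times$-equivariant map
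$(\St_G\boxtimes1)[-2]\to R\Gamma_c(Z^\flat)$ such that the cohomology of its cone has a
finite filtration on whose graded pieces $D^\times$ acts by $|\Nrd|$ or $|\Nrd|^2$.
\end{lem}

\begin{proof}
We use a version of the fundamental complex of \cite{Or}. Put
\[
 Z_1=G\times^Q\Hom(U/e_1^\perp,B),\quad Z_2=G\times^P\Hom(U/X,B),\quad
 Z_{12}=G\times^{P\cap Q}\Hom(U/e_1^\perp,B).
\]
These spaces have proper maps $p_1$, $p_2$, $p_{12}$ to $Z^\flat$ with profinite fibers.
If $\iota$ is the inclusion of the origin, we have a complex
\[
 0\to\Lambda\to p_{1*}\Lambda\oplus p_{2*}\Lambda\to p_{12*}\Lambda\to\iota_*\St_G\to0 .
\]
If $\beta$ has rank $2$ as an $F$-linear map, the stalk at $\beta$ is
$\Lambda\xrightarrow{\sim}\Lambda$. In rank $1$ it is
$\Lambda\to\Lambda\oplus C^\infty(\mathbb{P}^1(F))\to C^\infty(\mathbb{P}^1(F))$.
At the origin it is the standard resolution of $\St_G$. So the complex is exact.
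By (C1), $D^\times$ acts on the cohomology of $Z_1$ and $Z_{12}$ by $|\Nrd|$, and on
that of $Z_2$ by $|\Nrd|^2$.
\end{proof}

By these two results, $\varpi\in D^\times$ satisfies a polynomial equation on
$H^i_c(Z^\circ)$. So $H^i_c(Z^\circ)$ is the direct sum of its generalized isotypic
parts under $D^\times$.

\begin{cor}\label{cor:Z}
Let $\theta$ be an irreducible representation of $D^\times$ other than $|\Nrd|$ and
$|\Nrd|^2$. The generalized $\theta$-isotypic part of $H^i_c(Z^\circ)$ has the form
$V^i_\theta\boxtimes\theta$. The representation $V^i_\theta$ of $G$ is zero outside the
following cases.
\begin{enumerate}
\item If $\theta=1$ and $i=3$, it is $\St_G$.
\item If $\theta=|\Nrd|^3$ and $i=6$, it is $|\simil|^{-3}$.
\item If $\omega_\theta=\nu^{2k}$ and $i=k+2$ with $k\in\{1,2\}$, it is a direct sum of
 pairwise distinct irreducible supercuspidal representations.
\end{enumerate}
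\end{cor}

\begin{proof}
The trivial representation of $D^\times$ does not occur in $H^*_c(Z)$, so Lemma
\ref{lem:flat} settles $\theta=1$. For $\theta\ne1$, the lemma allows us to replace
$Z^\circ$ by $Z$. Proposition \ref{prop:Z} then gives the vanishing and ii).

In case iii), the center of $D^\times$ acts by $\omega_\theta$ on all twisted
coinvariants of the part in question, and hence on this part itself. So it has the form
$V\boxtimes\theta$. As the diagonal $F^\times$ acts trivially on $Z$, $V$ has a central
character. Since $\theta\ne|\Nrd|^k$, we have $V_{N,\psi}=0$ for all degenerate $\psi$,
including $\psi=1$. Characters trivial on $N\cap N_Q$ are degenerate, so
$V_N=V_{N_Q}=0$. Thus $V$ is a direct sum of irreducible supercuspidal representations.
The representation $C^\infty(D^\times/E^\times)$ is multiplicity free \cite{Wa}, so
$\dim V_{N,\psi}\le1$ for all $\psi$. Hence no summand of $V$ is repeated.
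\end{proof}

\section{Jacquet modules of the cohomology}\label{sec:Jacquet}
Consider bundles with a symplectic form valued in a line bundle $\mathcal{L}$, together
with a surjection with Lagrangian kernel onto a given bundle $\mathcal{Q}$.
These are the same as torsors under $\mathrm{Sym}^2\mathcal{Q}^\vee\otimes\mathcal{L}$.
For $(\mathcal{Q},\mathcal{L})=(\cE_1,\cO(1))$ or $(\cO^2,\cO)$, this bundle is $\cO^3$.
In these cases the isomorphisms between two such objects form a pro-\'etale
$F^3$-torsor \cite[Proposition II.2.5]{FS}.

\subsection{The parabolic subgroup of $J$}
\begin{prop}\label{prop:JacJ}
There is a $G\times M_J\times W$-equivariant exact sequence
\[
 \cdots\to O^i\to r_{P_J}(H^i_{\RZ})\to C^i\to O^{i+1}\to\cdots,
\]
where
\[
 O^i=H^i_c(Z^\circ)\otimes H^0_c(\cT)\otimes\delta_{P_J}^{1/2},\qquad
 C^i=i_P\bigl(H^{i-2}_c(\LT)(-1)\boxtimes C_c^\infty(F^\times)\bigr).
\]
In $C^i$, the elements $(d_G,a_G)\in M_P$ and $(d_J,a_J)\in M_J$ act on $\LT$ by
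$(d_G,d_J)$, and on $F^\times$ by $a_J/a_G$.
\end{prop}

\begin{proof}
To $(\alpha,t)$ we attach the composite $\beta\colon U\otimes\cO\to\cE\to\cE_1$ and the
Lagrangian $L=\Ker\alpha(\infty)$. Let $\cE_L\supset U\otimes\cO$ be obtained by
allowing a simple pole along $L$ at $\infty$. It carries the perfect form
$t\ang{\ ,\ }$, and $\alpha$ extends to an isometry $\cE_L\cong\cE$.
By the remark above, $\cM/N_J$ is the space of triples $(\beta,t,L)$ such that
$\beta\in Z$ and $\beta$ extends to a surjection $\cE_L\to\cE_1$.
The map $\beta$ extends to $\cE_L$ exactly when $L\subset\Ker\beta(\infty)$.

If $\beta\in Z^\circ$, this forces $L=\Ker\beta(\infty)$. So this open part of $\cM/N_J$
is $Z^\circ\times\cT$.

On the closed complement, $\beta\in Z^\flat$ is generically surjective, so it kills a
unique Lagrangian subspace of $U$. The complement is therefore $G\times^PS$, where $S$
is the locus $\beta(X)=0$. On $S$ we have an injection
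$\bar\beta\colon(U/X)\otimes\cO\to\cE_1$. The conditions on the triple say that
$\det\bar\beta$ vanishes at $\infty$, and that $L$ lies in the hyperplane
$\Ker\beta(\infty)$ and differs from the fiber of $X\otimes\cO$.
The Lagrangians in a hyperplane form a projective line. Hence
$(\beta,t,L)\mapsto(\bar\beta,t/\det\bar\beta)$ makes $S$ a bundle of affine lines over
$\LT\times F^\times$. Now apply excision and (C1)--(C3), noting that
$C_c^\infty(F^\times)\otimes|a_J|^{3/2}\cong C_c^\infty(F^\times)\otimes|a_G|^{3/2}$.
\end{proof}

\subsection{The maximal parabolic subgroups of $G$}
\begin{prop}\label{prop:Siegel}
The $J$-supercuspidal part of $r_P(H^i_{\RZ})$ vanishes for $i\ge5$.
For every $i$, an element $w\in W$ acts on this part as $|s|^{-3/2}m_s^{-1}$, where
$s=\Art^{-1}(w)$.
\end{prop}

\begin{proof}
Let $Z'$ be the space of maps $\gamma\colon X\otimes\cO\to\cE$ with isotropic image.
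Writing $\gamma(e_1)=(x_1,x_2)$ and $\gamma(e_2)=(y_1,y_2)$ identifies $Z'$ with $Z$.
Let $Z'^\circ$ be the open locus where $\gamma$ is the inclusion of a subbundle.
Its complement has three strata. Two of them are the origin and the locus of $F$-rank
$1$, which is a bundle over $\mathbb{P}^1(F)$ with fiber $B^2\setminus0$.
The derived group of $J$ acts trivially on their cohomology.
On the third, $\gamma$ is injective and its saturation is a rational Lagrangian, so (C3)
applies. Hence $H^i_c(Z'^\circ)$ and $H^i_c(Z')$ have the same $J$-supercuspidal part.
It is zero for $i\ge5$, because $H^i_c(Z)$ is then finite-dimensional.

As in the previous proof, $\cM/N$ is the space of triples $(\gamma,t,L)$, where $L$ is a
Lagrangian in the fiber of $\cE$ at $\infty$, and $\gamma$ makes $X\otimes\cO$ a
Lagrangian subbundle of $\cE^L=\{v\in\cE\mid v(\infty)\in L\}$.
Over $Z'^\circ$, $L$ must be the image of $\gamma(\infty)$. So this open part is
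$Z'^\circ\times\cT$. The complement is $J\times^{P_J}S'$, where $S'$ is the locus
$\gamma(X)\subset\cE_0$. There $\gamma(\infty)$ has rank $1$, and $L$ is any Lagrangian
that contains its image and differs from the fiber of $\cE_0$. So $S'$ is a bundle of
affine lines over a space on which $N_J$ acts trivially, and (C3) applies again.

The part in question is thus the $J$-supercuspidal part of
$H^i_c(Z')\otimes H^0_c(\cT)\otimes\delta_P^{1/2}$. The pair $(m_s,w)$ acts trivially on
the first two factors, and $\delta_P(m_s)=|s|^{-3}$.
\end{proof}

Let $Y=B^2\setminus0$ be the space of non-zero sections $x$ of $\cE$.
Such a section vanishes nowhere, and $\mathcal{G}_x=x^\perp/\cO x$ has rank $2$ and
determinant $\cO(1)$. Let $Y^\circ$ be the open locus where $\mathcal{G}_x\cong\cE_1$.
Let $\wt Y\to Y^\circ$ be the torsor of such isomorphisms of determinant $1$; its group
is $D^1=\Ker\Nrd$. A destabilizing line subbundle of $\mathcal{G}_x$ is the same as a
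rational Lagrangian containing $x$. Hence
$Y\setminus Y^\circ\cong J\times^{P_J}(B\setminus0)$.

\begin{prop}\label{prop:Klingen}
The quotient $\cM/N_Q$ is the space of pairs $(x,\bar\alpha)$, where $x\in Y$ and
$\bar\alpha\colon(e_1^\perp/Fe_1)\otimes\cO\to\mathcal{G}_x$ is injective.
\begin{enumerate}
\item The part over $Y^\circ$ is $(\wt Y\times\LT)/D^1$. The derived group of $J$ acts
 trivially on $H^n_c(\wt Y)$ for $n\ge4$.
\item Each cohomology group of the complement has the form $\ind_RV$, where
 $R=(P\cap M_Q)\times P_J\subset M_Q\times J$. The unipotent radical of $R$ acts
 trivially on $V$, and some central element of its Levi quotient acts by $|\varpi|$.
\end{enumerate}
\end{prop}

\begin{proof}
To $\alpha$ we attach $x=\alpha(e_1)$ and the induced map $\bar\alpha$. Conversely, a
pair $(x,\bar\alpha)$ gives $t=\det\bar\alpha$, and the Lagrangian $L\ni x(\infty)$ that
corresponds to the image of $\bar\alpha(\infty)$. Then $\cE^L$ has a self-dual flag
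whose graded pieces are identified with those of $U\otimes\cO$.
As $\cO$-torsors are pro-\'etale locally trivial, the isometries
$U\otimes\cO\cong\cE^L$ inducing these identifications form an $N_Q$-torsor.

i) The first claim is now clear. By excision, $H^4_c(Y^\circ)=H^4_c(Y)$ is a line.
So $Y^\circ$, which is open in a two-dimensional polydisc, is geometrically connected.
Hence $H^4_c(\wt Y/K)$ is finite-dimensional for every open $K\subset D^1$, and the
derived group of $J$ acts trivially on it. There is no cohomology above degree $4$.

ii) For $x$ in $\cE_0$, the bundle $\mathcal{G}_x$ is an extension of a line bundle of
degree $0$ by $\cE_0/\cO x\cong\cO(1)$. So $\bar\alpha$ maps a unique $F$-line into
$\cE_0/\cO x$. The complement is therefore induced from the $R$-stable locus where $x$
lies in $\cE_0$ and this line is $Fe_2$. That locus is a torsor under the sections of
$\cO(1)$ over the space of pairs $(x,\mathrm{gr}\,\bar\alpha)$.
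The unipotent radical of $R$ acts by fiberwise translations. Consider the central
element of the Levi quotient that is $\varpi$ on $X$ and $\cE_0$, and $1$ on $U/X$ and
$\cE/\cE_0$. It fixes the base and scales the fibers by $\varpi$. Now apply (C1).
\end{proof}

\begin{cor}\label{cor:exponents}
Let $\rho$ be as in Theorem \ref{thm:main} iii), and let $\pi\boxtimes\ang{\sigma'}$ be
an irreducible subquotient of $H^{i,0}[\rho]$. If $\pi=\pds$ (resp.\ $\pi=\pnt$), then
$i\le4$ and $\sigma'\cong\sigma\nu^{1/2}$ (resp.\ $\sigma'\cong\sigma\nu^{-1/2}$).
\end{cor}

\begin{proof}
The representation $\pi^\vee\boxtimes\rho\boxtimes\sigma'\nu^{-3/2}$ is a subquotient of
$H^i_{\RZ}$. Let $\pi\subset I^\pm$. By (R3),
$\pi^\vee\subset I^\pm\otimes\omega_\pi^{-1}$.

If $\phi_0\ne0$, then $r_P(\pi^\vee)$ has the quotient
$\pi_0^\vee\boxtimes\sigma^{-1}\nu^{\pm1/2}$. The element $m_s=(s,s^{-1})$ acts on it by
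$(\sigma\nu^{\pm1/2})(s)^{-1}$. Proposition \ref{prop:Siegel} gives both claims.

If $\phi_0=0$, then $r_Q(\pi^\vee)\otimes\delta_Q^{-1/2}$ has a quotient on which
$\GL_2(F)$ acts by $(\pi_0\nu^{\pm1/2-1})^\vee$. By (C2) and Proposition
\ref{prop:Klingen}, this supercuspidal representation, together with $\rho$, comes from
$H^{i-1}_c(\wt Y)\otimes H^1_c(\LT)$ with $i-1\le3$. The group $\GL_2(F)\times W$ acts
only on the second factor. So Theorem \ref{thm:LT} gives
$\sigma'\nu^{-3/2}\cong\sigma\nu^{\pm1/2-3/2}$.
\end{proof}

\section{Application of the spectral action}\label{sec:spectral}
In this section $\rho$ is supercuspidal, with parameter $\phi$. Let $\varphi$ be the
representation of $W$ obtained from $\phi$ by replacing $S_2$ with
$\nu^{1/2}\oplus\nu^{-1/2}$. It is multiplicity free by (R2).
It is the Fargues-Scholze parameter of $\rho$, by \cite[Theorem 1.1 (1)]{Ha1} in case
iii) and by \cite[Theorem II]{DHKZ} in case iv).

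\begin{thm}\label{thm:length}
\begin{enumerate}
\item As a representation of $G$, $\bigoplus_iH^{i,0}[\rho]$ is semisimple of length
 $4$. Under $G\times W$ its composition factors are
 $\pi_{\sigma'}\boxtimes\ang{\sigma'}$, one for each irreducible summand $\sigma'$ of
 $\varphi$. Each $\pi_{\sigma'}$ is supercuspidal or, in case iii), one of $\pds$ and
 $\pnt$.
\item A supercuspidal representation has the same multiplicity in $H^{i,0}[\rho]$ and in
 $H^{6-i,0}[\rho]$. The multiplicity of $\pds$ in $H^{i,0}[\rho]$ equals that of $\pnt$
 in $H^{7-i,0}[\rho]$.
\end{enumerate}
\end{thm}

Let $j_G$ and $j_J$ be the open immersions, into the stack of $\GSp_4$-bundles, of the
strata of $U\otimes\cO$ and of $\cE$. Put $A=j_{J!}\rho^\vee$, a compact object.
Let $T$ be the minuscule Hecke operator for which
\[
 \Phi:=j_G^*TA=R\Gamma_c(\cM)\otimes^{L}_J\rho^\vee\,[3](3/2)
\]
(\cite[\S IX.3]{FS}). Thus $H^{i-3}(\Phi)=H^{i,0}[\rho]^\vee(3/2)$.
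We use the following results of \cite{FS}. Vector bundles on the stack of $L$-parameters
act monoidally on compact objects, and $T$, with its action of $W$, is the action of a
tautological bundle $\mathcal{V}$ of rank $4$ (Corollary X.1.3).
Its fiber at the parameter of $\rho^\vee$ is $\varphi$. (The other sign convention would
give $\varphi^\vee$, which \eqref{eq:twist} rules out.)
The functor $T$ commutes with $\mathbb{D}$ if $W$ is ignored (Theorem IX.2.2), and so do
$j_{G!}$ and $j_{J!}$. Finally, the parameters are compatible with parabolic induction,
with contragredients, and with the correspondence for $\GL_n$ (Theorem I.9.6).

\begin{lem}\label{lem:support}
We have $TA=j_{G!}\Phi$.
\end{lem}

\begin{proof}
Up to shift and twist, the stalk of $TA$ at a bundle $\cE'$ is
$R\Gamma_c(\cM')\otimes^L_J\rho^\vee$, where $\cM'$ is defined like $\cM$ with $\cE'$ in
place of $U\otimes\cO$. Assume that $\cM'\neq\varnothing$ and that $\cE'$ is non-trivial.
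The first step of the Harder-Narasimhan filtration of $\cE'$ is isotropic, with slope in
$(0,1/2]$. So it is $\cO(1/2)$, and its image in $\cE$ is a rational Lagrangian.
This Lagrangian determines the image of $\cE'$. Hence $\cM'=J\times^{P_J}S$ for a torsor
$S$ under the automorphism group of $\cE'$. The group $N_J$ acts on $S$ through the
identity component of that group, which is the space of sections of $\cO(1)^3$.
By (C1) and (C3), the stalk vanishes.
\end{proof}

\begin{lem}\label{lem:split}
Let $u\in\Lambda[W]$ be such that $\varphi(u)$ has four distinct eigenvalues
$c_1,\dots,c_4$. Then $\Phi=\Phi_1\oplus\dots\oplus\Phi_4$ in the derived category of
$G$, where $u$ acts on $\Phi_k$ by $c_k$, and where $\Hom(\Phi_k,\Phi_k)$ and
$\Hom(\Phi_k,\Phi_k[1])$ are one-dimensional.
\end{lem}

\begin{proof}
Let $\mathcal{X}$ be the component of the stack of parameters that contains the
parameter of $\rho^\vee$. Let $\mathfrak{m}\subset\Gamma(\mathcal{X},\cO)$ be the
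corresponding maximal ideal, and $\mathcal{X}_0\subset\mathcal{X}$ its zero locus.
Let $\mathcal{D}$ be the full subcategory of the homotopy category formed by the compact
objects that are supported on $\mathcal{X}$ and killed by $\mathfrak{m}$.
It contains $A$. It is stable under shifts, direct summands and the action of vector
bundles.

Since $\mathcal{X}$ is the quotient of an affine scheme by a reductive group in
characteristic $0$, we have $\Hom(\mathcal{V}_1,\mathcal{V}_2)/\mathfrak{m}=
\Hom(\mathcal{V}_1|_{\mathcal{X}_0},\mathcal{V}_2|_{\mathcal{X}_0})$ for all vector
bundles $\mathcal{V}_1,\mathcal{V}_2$ on $\mathcal{X}$. So the monoidal category of
direct summands of such restrictions acts on $\mathcal{D}$.
On $\mathcal{V}|_{\mathcal{X}_0}$, the characteristic polynomial of $u$ is constant,
with roots $c_k$. Hence $\mathcal{V}|_{\mathcal{X}_0}$ is the direct sum of four line
bundles $\mathcal{L}_k$, the eigenspaces of $u$. The inverse of $\mathcal{L}_k$ is a
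summand of $\mathcal{V}^\vee|_{\mathcal{X}_0}$, so $\mathcal{L}_k$ acts on $\mathcal{D}$
by an equivalence. By Lemma \ref{lem:support}, $\mathcal{L}_k*A=j_{G!}\Phi_k$ for some
$\Phi_k$. Thus $\Hom(\Phi_k,\Phi_k[n])=\Ext^n_J(\rho^\vee,\rho^\vee)$. This is a line
for $n=0,1$, because the center of $J$ is $F^\times$.
\end{proof}

\begin{lem}\label{lem:brick}
Let $V$ be a representation of $G$ of finite length whose constituents are
supercuspidal, $\pds$ or $\pnt$. If $\Hom_G(V,V)$ and $\Ext^1_G(V,V)$ are
one-dimensional, then $V$ is irreducible.
\end{lem}

\begin{proof}
The representation $V$ is indecomposable, and the Bernstein center acts on it by
scalars. This settles the supercuspidal case. Otherwise its constituents are among
$\pds$ and $\pnt$. Write $I^\pm=i_R(\pi^\pm)$ with $R=P$ or $Q$.
The supercuspidal representations $\pi^+$ and $\pi^-$ have different central characters,
and the Weyl element exchanges them. So the map from the Bernstein variety of the Levi
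subgroup to that of $G$ is \'etale at $\pi^\pm$. Hence $r_R(V)$ is semisimple, and
$V\subset i_Rr_R(V)$ embeds in a direct sum of copies of $I^+$ and $I^-$.
The same argument for $V^\vee$ shows that $V$ is also a quotient of such a sum.

Suppose that $V$ is not semisimple. Then some map $I^\pm\to V$ is injective.
Its composite with a suitable projection $V\to I^\pm$ is non-zero on the socle, and so
is an automorphism. Thus $V\cong I^\pm$. But $\Ext^1_G(I^\pm,I^\pm)=\Ext^1(\pi^\pm,\pi^\pm)$
has dimension $2$, the rank of the center of the Levi subgroup.
So $V$ is semisimple, and therefore irreducible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:length}]
Since $\mathfrak{m}$ kills $TA$, every constituent of $H^{i,0}[\rho]$ has the same
Fargues-Scholze parameter as $\rho$. This parameter determines the supercuspidal support
of a non-supercuspidal constituent. Such a constituent is thus $\pds$ or $\pnt$ in case
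iii), and does not exist in case iv).

The diagonal $F^\times\subset G\times J$ acts trivially on $\cM$. So $\Phi$ comes from a
complex of representations with a fixed central character. By (R4), it is the direct sum
of its shifted cohomology groups. As $\varphi$ is multiplicity free, there is an element
$u$ as in Lemma \ref{lem:split}. By the Krull-Schmidt theorem each $\Phi_k$ is a shift
of a representation, and Lemma \ref{lem:brick}, applied to the contragredient, shows
that this representation is irreducible. So $H^*(\Phi)$ is semisimple of length $4$.

The sum of the multiplicity spaces of $H^*(\Phi)$ is a four-dimensional representation
of $W$, on which every $u$ as in Lemma \ref{lem:split} has the same trace as on
$\varphi$. Such elements span $\Lambda[W]$: for any $v$, the element $u+cv$ is one of
them for almost all $c\in\Lambda$. So this representation has semisimplification
$\varphi$, which proves i).

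By Lemma \ref{lem:support} for $\rho$ and $\rho^\vee$, we have
$\mathbb{D}\Phi\cong j_G^*Tj_{J!}\rho\,[-1]$. By (R3) and \eqref{eq:twist}, the right
hand side is $(\Phi\otimes\omega_\rho)[-1]$. Now ii) follows from (R3) and (R4).
\end{proof}

\section{Computation of the cohomology}\label{sec:comp}
We now prove Theorem \ref{thm:main}.

\subsection{Non-supercuspidal representations}
Fix $\tau$. Put $h(V)=\Hom_{M_J}(V,\tau\boxtimes\wt\chi)^{\sm}$ and
\[
 \mathcal{H}^i(\chi)=\Hom_J\bigl(H^i_{\RZ},\wt I(\chi)\bigr)^{\sm}
 =h\bigl(r_{P_J}(H^i_{\RZ})\bigr).
\]
The sequence in Proposition \ref{prop:JacJ} is graded by the valuation of $t/t_0$.
So it stays exact when we take $\omega_\tau$-coinvariants under the center of $J$.
By injectivity of $\wt\chi$, we obtain an exact sequence
\begin{equation}\label{eq:LES}
 \cdots\to h(O^{i+1})\to h(C^i)\to\mathcal{H}^i(\chi)\to h(O^i)\to h(C^{i-1})\to\cdots.
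\end{equation}
Theorem \ref{thm:LT} gives $h(C^i)=I_G(\pi_i,\wt\chi)\boxtimes\ang{\sigma_i}$.
Put $\chi_0=\chi\nu^{-3/2}$ and $\theta=\tau\otimes\chi_0^{-1}$.
The factor $F^\times$ of $M_J$ acts trivially on $Z^\circ$, and simply transitively on
the fiber of $\cT$. Hence
\[
 h(O^i)=\Hom_{D^\times}\bigl(H^i_c(Z^\circ),\tau\otimes\wt\chi_0\bigr)^{\sm},
\]
where $(g,d,w)\in G\times D^\times\times W$ acts on $\wt\chi_0$ through
$\simil(g)\Nrd(d)^{-1}\Art^{-1}(w)^{-1}$. Only the generalized $\theta$-isotypic part of
$H^i_c(Z^\circ)$ contributes, and $\partial$ is nilpotent on $h(O^i)$. So $h(O^i)$ has a
finite filtration on whose graded pieces $W$ acts by $\chi_0^{-1}=\ang{\chi}$.

First suppose that $\theta$ is $|\Nrd|$ or $|\Nrd|^2$. This means that $\tau$ is a
character and $\{\chi,\chi'\}=\{\sigma_3,\sigma_4\}$. Then
$\rho=I_J(\tau,\sigma_3)\cong I_J(\tau,\sigma_4)$ is irreducible. For either choice of
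$\chi$, the groups $H^{i,0}[\rho]$ and $H^{i,1}[\rho]$ are the kernel and cokernel of
$\partial$ on $\mathcal{H}^i(\chi)$. A Frobenius element has just two generalized
eigenvalues on \eqref{eq:LES}, given by $\ang{\sigma_3}$ and $\ang{\sigma_4}$.
To compute the part of $H^{i,j}[\rho]$ that belongs to $\ang{\sigma_n}$, we choose
$\chi\ne\sigma_n$. Then only $h(C^n)$ contributes. So this part is
$I_G(\pi_n,\chi)\boxtimes\ang{\sigma_n}$ for $(i,j)=(n,0)$, and zero otherwise.
This proves i) for such $\rho$.

For every other $\theta$, the character $\chi$ differs from all the $\sigma_i$.
The connecting maps in \eqref{eq:LES} then vanish, because they are $W$-equivariant.
By Corollary \ref{cor:Z}, we obtain
\begin{equation}\label{eq:SES}
 0\to I_G(\pi_i,\wt\chi)\boxtimes\ang{\sigma_i}\to\mathcal{H}^i(\chi)\to
 \Xi^i(\chi)\boxtimes\ang{\chi}\to0,\qquad \Xi^i(\chi)=(V^i_\theta)^\vee\otimes\chi_0 .
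\end{equation}
The three cases of Corollary \ref{cor:Z} are, in order, type (b) with
$\chi=\eta\nu^{3/2}$, type (b) with $\chi=\eta\nu^{-3/2}$, and type (a) with
$\chi=\xi\nu^{3/2-k}$. So $\Xi^i(\chi)=0$ if $(\tau,\chi)$ is not special.
Taking the kernel and cokernel of $\partial$ completes the proof of i).

Now let $(\tau,\chi)$ be special, and $\rho=S_J(\tau,\chi)$. By Lemma \ref{lem:inj},
$H^{i,0}[\rho]$ and $H^{i,1}[\rho]$ are the kernel and cokernel of
$\lambda\colon\mathcal{H}^i(\chi)\to\mathcal{H}^i(\chi')$.
The representations $\sigma_i$, $\chi$ and $\chi'$ are distinct. So $\lambda$ and $\mu$
respect \eqref{eq:SES} and vanish on the quotients. For $\pi_i\neq0$ they induce
\[
 I_G(\pi_i,\wt\chi)\xrightarrow{\ \lambda_G\ }I_G(\pi_i,\wt{\chi'})
 \xrightarrow{\ \mu_G\ }I_G(\pi_i,\wt\chi),\qquad\mu_G\lambda_G=\partial .
\]
Thus $\mu_G$ is surjective. So is $\lambda_G$, because $\lambda$ agrees, up to an
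automorphism of $\wt I(\chi')$, with the map $\mu$ attached to $\chi'$.
Neither map is an isomorphism, since by (R1) the two representations have different
irreducible subrepresentations. So both ends of the exact sequence
\[
 0\to\Ker\lambda_G\to I_G(\pi_i,\chi)\to\Ker\mu_G\to0
\]
are non-zero, and therefore $\Ker\lambda_G=S_G(\pi_i,\chi)$.
The snake lemma now gives the isomorphism and the exact sequence in ii), with $\Xi$ in
place of $\Theta$.

In type (b), $\Xi=\Theta$ by Corollary \ref{cor:Z}. In type (a), we apply Theorem
\ref{thm:ell} to $S_J(\tau,\xi\nu^{1/2})$ and take supercuspidal parts. This gives
\[
 \Xi^3(\xi\nu^{1/2})+\Xi^4(\xi\nu^{-1/2})=2\psc .
\]
Both terms are multiplicity free, so both equal $\psc$, and again $\Xi=\Theta$.
In type (a) the sequence in ii) splits by the Bernstein decomposition. In type (b) one
of its ends is zero, unless $\chi=\eta\nu^{3/2}$ and $i=3$. In that case
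$\rho=\St_J\otimes\eta$.

\subsection{Monodromy for the Steinberg representation}
By \eqref{eq:twist} we may take $\eta=1$. A Frobenius element splits the sequence over
$G$. So \eqref{eq:St} is proved, except that $\K$ is replaced by some extension $\K'$ of
$1$ by $\nu$. Put $I=i_Q\bigl(\delta_Q^{1/2}\otimes(1\boxtimes\St_2)\bigr)$, and
\[
 \mathcal{R}=R\Hom_{G\times J}\bigl(R\Gamma_c(\cM),I\boxtimes\St_J\bigr)
 =R\Hom_{M_Q\times J}\bigl(R\Gamma_c(\cM/N_Q),1\boxtimes\St_2\boxtimes\St_J\bigr).
\]
In the notation of Proposition \ref{prop:Klingen} ii), the second adjointness theorem
identifies $R\Hom(\ind_RV,1\boxtimes\St_2\boxtimes\St_J)$ with $R\Hom(V,1)$ over the Levi
quotient of $R$. This is zero, since a central element acts on $V$ by $|\varpi|\ne1$.
So only the part over $Y^\circ$ contributes to $\mathcal{R}$. That part is the pull-back
of $[\LT/D^\times]$ along the $F^\times\times J$-invariant map
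$Y^\circ\to[*/D^\times]$ given by $\mathcal{G}_x$. By base change and the last assertion
of Theorem \ref{thm:LT},
\[
 \mathcal{R}\cong R\Hom_{F^\times\times J}\bigl(R\Gamma_c(Y^\circ),1\boxtimes\St_J\bigr)
 \otimes\K[1],
\]
with $W$ acting only on $\K$. Hence $H^{-3}(\mathcal{R})$ is a direct sum of copies of
$\K$.

On the other hand,
$\mathcal{R}=R\Hom_G\bigl(I^\vee,R\Hom_J(R\Gamma_c(\cM),\St_J)^{\sm}\bigr)$.
The inner complex has the three groups in \eqref{eq:St} as its cohomology, in degrees
$-3$, $-4$ and $-5$. The representation $I^\vee=\ind_Q(1\boxtimes\St_2)$ has $\St_G$ as
a quotient, with multiplicity one. We thus get an edge map
\[
 H^{-3}(\mathcal{R})\to\Hom_G(I^\vee,\St_G\boxtimes\K')=\K'.
\]
The composition factors of its kernel and cokernel are among $\nu^2$ and $\nu^3$.
Those of its source and target are among $1$ and $\nu$. So it is an isomorphism, and
$\K'\cong\K$. This completes the proof of ii).

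\subsection{Supercuspidal representations}
Let $\rho$ be as in iii), and put $n=\dim\sigma$, so that $4/\#\Pi^G_\phi=2n$.
By Theorem \ref{thm:ell}, the coefficient of $\pds$ in $H[\rho]$ minus that of $\pnt$ is
$-2n$. By Theorem \ref{thm:length} i) and Corollary \ref{cor:exponents}, $\pds$ can
occur only in a single factor $\pds\boxtimes\ang{\sigma\nu^{1/2}}$, and $\pnt$ only in a
single factor $\pnt\boxtimes\ang{\sigma\nu^{-1/2}}$. So both factors occur, the first in
odd degree and the second in even degree. These degrees are at most $4$ by Corollary
\ref{cor:exponents}, and their sum is $7$ by Theorem \ref{thm:length} ii).
Hence they are $3$ and $4$.

If $\phi_0\ne0$, there is one more factor $\pi\boxtimes\ang{\phi_0}$, with $\pi$
supercuspidal. Theorem \ref{thm:ell} gives $\pi=\psc$, and Theorem \ref{thm:length} ii)
puts it in degree $3$. This proves iii).

In case iv), Theorems \ref{thm:ell} and \ref{thm:length} i) show that every member of
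$\Pi^G_\phi$ is one of the $\pi_{\sigma'}$. By (R2), $\sigma'\mapsto\pi_{\sigma'}$ is
then a bijection onto $\Pi^G_\phi$. So each member occurs in a single degree, which is
$3$ by Theorem \ref{thm:length} ii). The proof of Theorem \ref{thm:main} is complete.
\qed

\begin{cor}\label{cor:degrees}
We have $H^i_{\RZ}\ne0$ if and only if $i\in\{3,4,6\}$.
\end{cor}

\begin{proof}
A non-zero finitely generated $J$-module $(H^i_{\RZ})^K$ has an irreducible quotient.
So $H^i_{\RZ}\ne0$ exactly when $H^{i,0}[\rho]\neq0$ for some $\rho$.
\end{proof}

\end{document}
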